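\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\begin{center}
{\bf\LARGE Frobenius summands and differential operators on $F$-regular hypersurfaces and Schubert varieties}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}

\begin{abstract}
We study Frobenius direct images of normal singularities with a torus action of complexity one. We give a sufficient condition for finite $F$-representation type, and an obstruction both to this property and to the simplicity of the ring of differential operators. It follows that in every positive characteristic there is a three-dimensional strongly $F$-regular hypersurface whose ring of differential operators is not simple. We also show that both properties fail for certain Schubert varieties of type $\mathbf{A}$.
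\end{abstract}

\section{Introduction}\label{1}
All rings and varieties below are defined over an algebraically closed field $k$ of characteristic $p>0$, and $q$ always denotes a power of $p$.

The ring $D(R)$ of differential operators of a smooth affine variety $\Spec R$ is simple, and it is an old problem to decide for which singularities this remains true. In positive characteristic the natural candidates are the strongly $F$-regular ones. Indeed, Smith showed that an $F$-pure domain $R$ is a simple $D(R)$-module exactly when it is strongly $F$-regular \cite[Thm.~2.2]{Sm}. Smith and Van den Bergh proved that the ring $D(R)$ itself is simple if a graded ring $R$ is strongly $F$-regular and has {\em finite $F$-representation type} (FFRT), which means that the modules $R^{1/q}$ are built from finitely many indecomposables \cite{SV}. As far as we know, it has remained open whether the second hypothesis can be removed. In this paper we show that it cannot.

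The examples are easy to write down. Let $f(x,y)$ be a product of $n$ pairwise non-proportional linear forms. Then
$$R=k[u,v,x,y]/(uv-f)$$
is strongly $F$-regular, and we will see that $D(R)$ is not simple if $p$ is odd and $n\ge5$, or if $p=2$ and $n\ge7$ (Theorem \ref{thm:cA}).

A related problem is to determine which of the familiar $F$-regular rings have FFRT. Invariant rings of linearly reductive groups do \cite{SV}, and so do the Pl\"ucker rings of Grassmannians of planes when $p$ is large \cite{RSV}. On the other hand, a hypersurface of Singh and Swanson \cite{SS} does not, because of a theorem of Takagi and Takahashi on local cohomology \cite{TT}. Schubert varieties are strongly $F$-regular \cite{LRT}. We show that in every characteristic there is a Schubert variety in the flag variety of $GL_{27}$ which has an affine open subset without FFRT and with a non-simple ring of differential operators (Theorem \ref{thm:Schubert}).

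All these singularities carry a torus action of complexity one. The invariant rational functions then define a curve $C$, and over each point $P\in C$ there are finitely many invariant divisors. Let $d_P$ be their number, counted with multiplicity. We prove that FFRT holds if $C=\mathbb{P}^1$ and $\sum(1-1/d_P)<2$, that is, if the $d_P$ are the arm lengths of a Dynkin diagram (Proposition \ref{prop:Dynkin}). In the other direction, we use the components of the reducible fibers to single out one summand of $R^{1/q}$ which has rank $q$ and very few endomorphisms (Theorem \ref{thm:main}). For factorial rings with reduced fibers and $p\ge5$, the two results together decide FFRT (Corollary \ref{cor:factorial}). We do not obtain a complete classification for all rings of complexity one.

The closest earlier work is that of Hara and Ohkawa \cite{HO}, who studied FFRT for two-dimensional graded rings through vector bundles on orbifold curves. We follow their idea of comparing Frobenius summands with bundles on a weighted projective line. In dimension two the weights come from multiple fibers, and $F$-regularity forces them to be of Dynkin type. In higher dimension reducible fibers also contribute, and $F$-regularity does not bound this contribution. Frobenius summands of hypersurfaces $uv=f$ were described by Alhazmy and Katzman \cite{AK}, who proved FFRT when $f$ is a monomial. Our estimate of symbols goes back to the work of Bernstein, Gelfand and Gelfand on the cubic cone \cite{BGG}, and it is close to Sun's proof of the stability of Frobenius direct images on curves \cite{Su}. Mallory \cite{Ma} disproved FFRT for cones over many non-Fano varieties by showing that they have no differential operators of negative degree. A positively graded strongly $F$-regular ring always has such operators, which is why we work with one summand at a time.

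The paper is organized in the following way. In Section \ref{2} we describe the Frobenius summands of a ring of complexity one and treat the Dynkin case. In Section \ref{3} we bound the endomorphisms of a suitable summand by a computation in the formal neighborhood of each point of $C$ (Lemma \ref{lem:local}), and deduce the main theorem. In Section \ref{4} we apply it to hypersurfaces and to Schubert varieties.

\section{Frobenius summands of rings of complexity one}\label{2}
In this section we fix the notation and give a necessary condition and a sufficient condition for FFRT.

\subsection{Invariant divisors and graded summands}\label{2.1}
Let $M$ be a lattice, and let $R=\bigoplus_{u\in M}R_u$ be a finitely generated normal graded domain whose degrees generate $M$. We say that $R$ is {\em of complexity one} if the following conditions hold.

\noindent$\bullet$ Some linear form on $M$ is positive on the degrees of a set of homogeneous generators of $R$. In particular $R_0=k$.

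\noindent$\bullet$ The field $K$ of homogeneous fractions of degree zero is the function field of a smooth projective curve $C$.

We denote the genus of $C$ by $g$, the torus with character lattice $M$ by $T$, and the homogeneous maximal ideal of $R$ by $\mathfrak{m}$.

We recall the usual description of such a ring (cf.~\cite{AH}). Choose fractions $z^u$ of degree $u$ with $z^{u+u'}=z^uz^{u'}$. Inverting all nonzero homogeneous elements of $R$ gives $\bigoplus_u Kz^u$. Let $E\subset\Spec R$ be a $T$-invariant prime divisor, and put $n_E(u)=\ord_E(z^u)$. If $\ord_E$ is trivial on $K$, we call $E$ {\em horizontal}. Otherwise $\ord_E|_K=l_E\ord_P$ for a point $P\in C$ and an integer $l_E\ge1$. We then say that $E$ lies {\em over} $P$ with {\em multiplicity} $l_E$.

Since $R$ is normal, a homogeneous fraction belongs to $R$ if and only if its order along every invariant prime divisor is non-negative. An invariant open subset of $\Spec R$ is the product of $T$ and an open subset of $C$. Hence there are only finitely many horizontal divisors, and over almost every $P$ there is a single divisor $E$, which has $l_E=1$ and $n_E=0$. There is at least one divisor over every $P$, since otherwise a nonconstant function on $C$ with a pole only at $P$ would belong to $R_0$. We put
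$$d_P=\sum_{E\text{ over }P}l_E\ \ge1.$$

The $R$-module $R^{1/q}$ is graded by $\frac1qM$, and the Krull--Schmidt theorem holds for finitely generated graded modules.

\begin{dfn}[cf.~\cite{SV}]
The ring $R$ has {\bf finite $F$-representation type} if, up to isomorphism and shift of degrees, only finitely many indecomposable graded modules occur as direct summands of the modules $R^{1/q}$.
\end{dfn}

Indecomposable graded modules remain indecomposable after completion at $\mathfrak{m}$, and two of them with isomorphic completions differ by a shift. So FFRT is a property of the complete local ring and does not depend on the grading.

It is often convenient to regard $R$ as a module over its subring $R^q$ instead. It is the direct sum of the modules
$$R_{[a]}=\bigoplus_{u\in a+qM}R_u\qquad(a\in M/qM).$$
Each $R_{[a]}$ is torsion-free of rank $[K:K^q]=q$. We write $\End_0(R_{[a]})$ for the algebra of its $R^q$-linear endomorphisms of degree zero.

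\begin{lem}\label{lem:many}
If $R$ has FFRT, then there is $\varepsilon>0$ such that $\dim_k\End_0(R_{[a]})\ge\varepsilon q^2$ for all $q$ and $a$.
\end{lem}

{\em Proof.} Let $x_1,\dots,x_s$ be homogeneous generators of $R$. The module $R^{1/q}$ is generated by the monomials $\prod x_i^{e_i/q}$ with $0\le e_i<q$, whose degrees lie in a bounded set independent of $q$. The summand corresponding to $R_{[a]}$ has its degrees in a single coset of $M$, so the number of different degrees of its minimal generators is bounded independently of $q$ and $a$. Thus each of the finitely many indecomposable modules occurs in it with a bounded number of different shifts.

It follows that there are constants $b$ and $\rho$ such that $R_{[a]}$ is a direct sum of copies of at most $b$ graded modules, each of rank at most $\rho$. One of them occurs at least $q/(b\rho)$ times, and $\End_0(R_{[a]})$ contains a matrix algebra of that size.
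\qed

\subsection{The Dynkin case}\label{2.2}
A {\em parabolic bundle} of type $(d_P)$ on $C$ consists of a finite-dimensional $K$-vector space $V$ and, for every $P$, a weakly decreasing chain of $\mathcal{O}_{C,P}$-lattices $(V_{P,j})_{j\in\mathbb{Z}}$ in $V$. We require that $V_{P,j+d_P}=\mathfrak{m}_PV_{P,j}$ and that the $V_{P,0}$ be the stalks of a vector bundle, called the underlying bundle.

When $C=\mathbb{P}^1$, these objects are the vector bundles on the weighted projective line with weights $d_P$. We use the following consequence of their classification.

\begin{thm}[\cite{GL}, \cite{CB}]\label{thm:GL}
Assume that $C=\mathbb{P}^1$ and $\sum_P(1-1/d_P)<2$. Then the ranks of the indecomposable parabolic bundles of type $(d_P)$ are bounded, and only finitely many of them have an underlying bundle of any given degree.
\end{thm}

\begin{prop}\label{prop:Dynkin}
If $C=\mathbb{P}^1$ and $\sum_P(1-1/d_P)<2$, then $R$ has FFRT.
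\end{prop}

{\em Proof.} Fix a bounded fundamental domain for $M$ in $M\otimes\mathbb{R}$. Then $R^{1/q}$ is the direct sum of the modules
$$N_\chi=\bigoplus_{u\in M}(R^{1/q})_{\chi+u},$$
where $\chi$ runs over the points of $\frac1qM$ in this domain. Put $V=K^{1/q}$. For a divisor $E$ over $P$ and an integer $i$, put
$$\theta(E,i)=\frac{i-n_E(\chi)}{l_E},\qquad V(E,i)=\{f\in V\mid \ord_Pf\ge\theta(E,i)\}.$$
Let $\Sigma\subset M$ be the set of all $u$ such that $n_E(u)\ge-n_E(\chi)$ for every horizontal $E$. The valuative description of $R$ gives
\begin{equation}\label{eq:functor}
N_\chi\cong\bigoplus_{u\in\Sigma}\Bigl(\bigcap_{E\text{ not horizontal}}V(E,-n_E(u))\Bigr)z^u.
\end{equation}

For each $P$, order the pairs $(E,i)$ with $E$ over $P$ by the value of $\theta(E,i)$, breaking ties by a fixed order of the divisors. Number these pairs consecutively by $\mathbb{Z}$, giving the number $0$ to $(E_P,0)$ for a fixed divisor $E_P$ over $P$. Since $\theta(E,i+l_E)=\theta(E,i)+1$, the lattices $V(E,i)$ now form a parabolic bundle $\mathcal{V}_\chi$ of type $(d_P)$.

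Once $\Sigma$ and the numberings are fixed, the right-hand side of (\ref{eq:functor}) makes sense for any parabolic bundle of this type. It is an $R$-module, because the lattices $V(E,i)$ decrease with $i$ and $fV(E,i)=V(E,i+\ord_Ef)$ for $f\in K^\times$. Thus it defines an additive functor to graded $R$-modules. As $\chi$ stays in a bounded set, there are only finitely many possibilities for $\Sigma$ and for the numberings. So only finitely many functors arise, and it is enough to show that the $\mathcal{V}_\chi$, for all $q$ and $\chi$, have only finitely many indecomposable summands up to isomorphism.

The underlying bundle of $\mathcal{V}_\chi$ is the direct image of a line bundle $\mathcal{O}(e)$ under the $q$-th power Frobenius map of $\mathbb{P}^1$, where $e/q$ is bounded. Suppose that $\mathcal{O}(j)$ is a summand of it. By the projection formula, both $H^0(\mathcal{O}(e-qj))$ and $H^1(\mathcal{O}(e-q(j+2)))$ are nonzero, and hence $e/q-2<j\le e/q$. Therefore the underlying bundles of the summands of $\mathcal{V}_\chi$ have bounded slopes. The claim follows from Theorem \ref{thm:GL}.
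\qed

\section{Summands with few endomorphisms}\label{3}
In this section we give a condition under which one of the modules $R_{[a]}$ has too few endomorphisms for FFRT to hold, or for $D(R)$ to be simple (Theorem \ref{thm:main}). An endomorphism will be viewed as a differential operator on $C$, and each reducible fiber will force its symbol to vanish.

We begin with an elementary estimate. Let $\tau$ be the shift operator on functions $\mathbb{Z}\to k$, so that $(\tau\psi)(y)=\psi(y+1)$.

\begin{lem}\label{lem:zeros}
Let $1\le m\le r$ with $p\nmid r$, and let $s\ge1$. Let $\psi:\mathbb{Z}\to k$ be a nonzero function of period $q$ with $(\tau-1)^{n+1}\psi=0$. If
$$\psi(j+ri)=0\qquad(0\le j<m,\ 0\le i<s),$$
then $rs\le(r-m+1)n$.
\end{lem}

{\em Proof.} Take a primitive $r$-th root of unity $\zeta\in k$, and put
$$\gamma(y)=\prod_{j=m}^{r-1}(\zeta^y-\zeta^j).$$
The functions $\gamma$ and $\psi$ are nonzero and have coprime periods, so $\gamma\psi\ne0$. This product vanishes at the $rs+r-m$ consecutive integers $m-r\le y\le rs-1$.

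Since $\gamma$ is a linear combination of the functions $\zeta^{iy}$ with $0\le i\le r-m$, the product is annihilated by
$$\prod_{i=0}^{r-m}(\tau-\zeta^i)^{n+1}.$$
This is a monic polynomial in $\tau$ of degree $(r-m+1)(n+1)$ with nonzero constant term. A nonzero solution of such a recurrence cannot vanish at that many consecutive integers. Hence
$$rs+r-m\le(r-m+1)(n+1)-1,$$
which is the assertion.
\qed

\vspace{3mm}

Let $t\in K$ be a uniformizer at a point $P\in C$. Every nonzero $\phi\in\End_{K^q}(K)$ can be written uniquely as
$$\phi=\sum_{i=0}^nc_i\partial^{[i]},\qquad n<q,\quad c_i\in K,\quad c_n\ne0,$$
where $\partial^{[i]}$ is the $K^q$-linear operator with $\partial^{[i]}t^a=\binom ait^{a-i}$. The integer $n$ is the order of $\phi$ as a differential operator. Its symbol $\sigma(\phi)=c_n(d/dt)^{\otimes n}$ is a rational section of $T_C^{\otimes n}$ which depends neither on $P$ nor on $t$.

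\begin{lem}\label{lem:local}
Let $1\le m\le r$ with $r\mid q-1$, and let $\theta\in\mathbb{Z}$. Assume that $\phi$ preserves the $m$ fractional ideals
$$t^{\,\theta-j(q-1)/r}\,\mathcal{O}_{C,P}\qquad(0\le j<m).$$
Then $\ord_P\sigma(\phi)\ge n(m-1)/r$.
\end{lem}

{\em Proof.} Write $\ord_Pc_n=n-s$. We may assume that $s\ge1$. Expand $c_i=\sum_lc_{i,l}t^l$ in $k(\!(t)\!)$. For $a\in\mathbb{Z}$, the coefficient of $t^{a-s}$ in $\phi(t^a)$ is
$$\varphi(a)=\sum_{i=0}^nc_{i,i-s}\binom ai.$$
This function has period $q$ because $n<q$. It satisfies $(\tau-1)^{n+1}\varphi=0$, and it is nonzero because $(\tau-1)^n\varphi=c_{n,n-s}\ne0$.

Put $\rho=-(q-1)/r$, so that $r\rho\equiv1\pmod q$. Since $\phi$ preserves $t^{\theta+j\rho}\mathcal{O}_{C,P}$, we have
$$\varphi(\theta+j\rho+i)=0\qquad(0\le j<m,\ 0\le i<s).$$
Now put $\psi(y)=\varphi(\theta+\rho y)$. It has period $q$, and it is nonzero since $\rho$ is invertible modulo $q$. It is annihilated by $(\tau-1)^{n+1}$ since $\tau-1$ divides $\tau^\rho-1$ in $k[\tau^{\pm1}]$. Finally,
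$$\psi(j+ri)=\varphi(\theta+j\rho+i)=0$$
for $i$ and $j$ as above. Lemma \ref{lem:zeros} gives $rs\le(r-m+1)n$, that is, $n-s\ge n(m-1)/r$.
\qed

\vspace{3mm}

The next definition describes the situation in which the fractional ideals of this lemma are produced by invariant divisors.

\begin{dfn}\label{dfn:system}
A {\bf balanced system} on a ring $R$ of complexity one consists of

\noindent$\bullet$ distinct points $P_1,\dots,P_\ell\in C$ and integers $1\le m_i\le r_i$,

\noindent$\bullet$ invariant prime divisors $E_{i,0},\dots,E_{i,m_i-1}$ of multiplicity one over $P_i$, and

\noindent$\bullet$ a common multiple $N\ge1$ of the $r_i$ with $p\nmid N$, and a nonzero homogeneous fraction $h$ such that
$$\ord_{E_{i,j}}h=\ord_{E_{i,0}}h+\frac{jN}{r_i}\qquad\text{for all }i,j.$$
The {\bf degree} of the system is
$$\kappa=2g-2+\sum_{i=1}^\ell\frac{m_i-1}{r_i}.$$
\end{dfn}

When $m_i=r_i$ for all $i$, the number $\kappa$ is the degree of the canonical class of the orbifold curve with a point of order $r_i$ at $P_i$. We allow $m_i<r_i$ in order to treat small characteristics.

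\begin{prop}\label{prop:end}
Suppose that a balanced system of degree $\kappa$ is given. Let $q\equiv1\pmod N$, and let $a$ be the degree of $H=h^{(q-1)/N}$. If $\kappa>0$, then $\End_0(R_{[a]})=k$. If $\kappa=0$, then $\dim_k\End_0(R_{[a]})\le q$.
\end{prop}

{\em Proof.} Let $\delta\in\End_0(R_{[a]})$ be nonzero, and extend it by zero on the other summands of $R$. Every localization of $R$ can be obtained by inverting $q$-th powers. Hence $\delta$ extends to the fraction field of $R$ and preserves all the local rings of $\Spec R$. As $\delta$ has degree zero, the formula
$$\delta(fH)=\phi(f)H\qquad(f\in K)$$
defines an element $\phi\in\End_{K^q}(K)$. It determines $\delta$, since $\delta$ commutes with all the $z^{qu}$. Let $n$ be the order of $\phi$.

For a divisor $E$ over $P$, the set of all $f\in K$ such that $fH$ is regular along $E$ is a fractional ideal of $\mathcal{O}_{C,P}$ preserved by $\phi$. There is such a divisor over every $P$. So Lemma \ref{lem:local} with $m=r=1$ shows that $\sigma(\phi)$ has no poles.

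For $E=E_{i,j}$, this fractional ideal is the power of $\mathfrak{m}_{P_i}$ with exponent
$$-\ord_{E_{i,j}}H=-\ord_{E_{i,0}}H-\frac{j(q-1)}{r_i}.$$
The same lemma gives $\ord_{P_i}\sigma(\phi)\ge n(m_i-1)/r_i$. Summing over all points of $C$, we obtain
\begin{equation}\label{eq:degree}
n(2-2g)=\sum_P\ord_P\sigma(\phi)\ge n\sum_i\frac{m_i-1}{r_i},
\end{equation}
that is, $n\kappa\le0$.

If $\kappa>0$, then $n=0$, and $\phi$ is multiplication by a regular function on $C$. So it is a constant.

If $\kappa=0$, then equality holds in (\ref{eq:degree}), and the divisor of $\sigma(\phi)$ is determined by $n$. Two symbols of the same order are therefore proportional. Hence each graded piece of the order filtration on $\End_0(R_{[a]})$ has dimension at most one, and only the orders $0,\dots,q-1$ occur.
\qed

\vspace{3mm}

We can now prove the main theorem. Recall that
$$D(R)=\bigcup_q\End_{R^q}(R)$$
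for every finitely generated $k$-algebra $R$ \cite[Thm.~1.4.9]{Y}. In our situation this ring is graded by $M$.

\begin{thm}\label{thm:main}
Let $R$ be a ring of complexity one which has a balanced system of degree $\kappa$.

\noindent{\rm(1)} If $\kappa\ge0$, then $R$ does not have FFRT.

\noindent{\rm(2)} If $\kappa>0$, then the ring $D(R)$ is not simple.
\end{thm}

{\em Proof.} Since $p\nmid N$, there are arbitrarily large $q$ with $q\equiv1\pmod N$. Thus (1) follows from Proposition \ref{prop:end} and Lemma \ref{lem:many}.

For (2), choose an invariant prime divisor $E$ of multiplicity one over some point of $C$. Let $\mathfrak{p}\subset R$ be its ideal, and let $c\in\mathfrak{p}$ be a nonzero homogeneous element. We show that $c$ generates a proper two-sided ideal of $D(R)$.

Suppose that $1=\sum_i\delta_ic\,\delta_i'$. We may assume that the operators are homogeneous and that each term has degree zero. Choose $q\equiv1\pmod N$ so large that all of them are $R^q$-linear, and let $a$ be as in Proposition \ref{prop:end}. Each term acts on $R_{[a]}$ by a constant, and one of these constants is nonzero. So we have a bijective composite
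$$R_{[a]}\xrightarrow{\ \delta'\ }R_{[b]}\xrightarrow{\ c\ }R_{[b']}\xrightarrow{\ \delta\ }R_{[a]}$$
for some $b,b'\in M$. The map $\delta$ is a surjection between torsion-free modules of the same rank, and hence it is bijective. Therefore the middle map is surjective, and $R_{[b']}\subset\mathfrak{p}$.

On the other hand, since $l_E=1$, we can multiply $z^{b'}$ by an element of $K$ to obtain a fraction of degree $b'$ and of order zero along $E$. Write it as $w_1/w_2$ with homogeneous $w_1,w_2\in R\setminus\mathfrak{p}$. Then $w_1w_2^{q-1}$ lies in $R_{[b']}$ but not in $\mathfrak{p}$. This is a contradiction.
\qed

\begin{cor}\label{cor:factorial}
Assume that $p\ge5$. Let $R$ be a factorial ring of complexity one in which all multiplicities $l_E$ are equal to one. Then $R$ has FFRT if and only if $C=\mathbb{P}^1$ and $\sum_P(1-1/d_P)<2$.
\end{cor}

{\em Proof.} One direction is Proposition \ref{prop:Dynkin}. If $g\ge1$, the empty system with $h=1$ has degree $\kappa\ge0$. Suppose that $g=0$ and $\sum(1-1/d_P)\ge2$. Then we can find points $P_i$ and integers $m_i\le d_{P_i}$ such that $(m_i)$ is one of
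$$(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6).$$
Take $r_i=m_i$ and $N=12$, and choose $m_i$ distinct divisors $E_{i,j}$ over $P_i$. Each $E_{i,j}$ is defined by a homogeneous prime element $w_{i,j}$, and $h=\prod w_{i,j}^{jN/r_i}$ gives a balanced system of degree zero. In both cases Theorem \ref{thm:main} applies.
\qed

\section{Hypersurfaces and Schubert varieties}\label{4}
In this section we construct balanced systems on strongly $F$-regular rings.

\subsection{The case of hypersurfaces}\label{4.1}
We use the following case of Glassbrenner's criterion \cite{Gl}. Let $R=k[x_1,\dots,x_s]/(F)$ be a positively graded domain, and let $c$ be a homogeneous polynomial, nonzero in $R$, such that $R[1/c]$ is regular. If $cF^{q-1}\notin(x_1^q,\dots,x_s^q)$ for some $q>1$, then $R$ is strongly $F$-regular. In particular it is normal.

\begin{thm}\label{thm:cA}
Let $f\in k[x,y]$ be a product of $n\ge2$ pairwise non-proportional linear forms. Then $R=k[u,v,x,y]/(uv-f)$ is strongly $F$-regular and has an isolated singularity.

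\noindent{\rm(1)} Let $p$ be odd. Then $R$ has FFRT if and only if $n\le3$. If $n\ge5$, then $D(R)$ is not simple.

\noindent{\rm(2)} Let $p=2$. If $n\ge6$, then $R$ does not have FFRT. If $n\ge7$, then $D(R)$ is not simple.
\end{thm}

{\em Proof.} The singularity is isolated because the plane curve $f=0$ is smooth outside the origin. The coefficient of $u^{q-1}v^{q-2}$ in $u(uv-f)^{q-1}$ is $f$. So the criterion applies with $c=u$ and $q>n$.

Give $x$ and $y$ the degree $(1,0)$, and give $u$ and $v$ the degrees $(0,1)$ and $(n,-1)$. Then $R$ is of complexity one and $K=k(x/y)$. Let $P$ be the zero of a linear form $\lambda$. If $\lambda\nmid f$, then $\lambda$ is a prime element of $R$ and $d_P=1$. If $\lambda\mid f$, there are two divisors over $P$, with ideals $(v,\lambda)$ and $(u,\lambda)$. Both have multiplicity one, and the orders of $u$ along them are $0$ and $1$.

For $n\le3$ we conclude by Proposition \ref{prop:Dynkin}. For the other assertions, take the $n$ zeros of $f$ with $m_i=2$ and $h=u$. If $p$ is odd, the choice $r_i=N=2$ gives $\kappa=n/2-2$. If $p=2$, the choice $r_i=N=3$ gives $\kappa=n/3-2$. Now apply Theorem \ref{thm:main}.
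\qed

\vspace{3mm}

There are also examples with only three special fibers.

\begin{prop}\label{prop:trinomial}
For $d_1,d_2,d_3\ge2$, the ring
$$R=k[x_{i,j}]/(F_1+F_2+F_3),\qquad F_i=x_{i,1}x_{i,2}\cdots x_{i,d_i},$$
is strongly $F$-regular. If $p\ge5$, it has FFRT if and only if $\sum1/d_i>1$. If $\sum1/d_i<1$ and $p\nmid d_1d_2d_3$, then $D(R)$ is not simple.
\end{prop}

{\em Proof.} The criterion applies with $c=F_2F_3$, since the monomial $F_1^{q-1}F_2F_3$ occurs in $c(F_1+F_2+F_3)^{q-1}$.

Grade $R$ by the lattice generated by the degrees of the variables with the relations $\deg F_1=\deg F_2=\deg F_3$. Then $R$ is of complexity one and $K=k(F_1/F_2)$. The divisors over $0,\infty$ and $-1$ are the prime divisors $\{x_{i,j}=0\}$ for $i=1,2$ and $3$ respectively, and they have multiplicity one. All other points have $d_P=1$. A monomial $h$ can be chosen with arbitrary orders along the $\{x_{i,j}=0\}$. So the statement on FFRT follows as in Corollary \ref{cor:factorial}, and the last statement follows by taking $m_i=r_i=d_i$.
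\qed

\begin{rem}
Our argument does not decide whether $D(R)$ is simple when $\kappa=0$, for example for $uv=x^4+y^4$ with $p$ odd.
\end{rem}

\subsection{The case of Schubert varieties}\label{4.2}
We first construct a variety $X_d$ whose special fibers have at least $d$, $d$ and $2$ components, and then locate it in a flag variety.

Fix $d\ge2$, and consider the ladder
$$\Lambda=\{(a,b)\mid 1\le a,b\le d,\ a+b\le d+2\}.$$
It is the union of the rectangles $[1,i]\times[1,d+2-i]$ for $2\le i\le d$. Let
$$Y=\Spec k[\alpha_a\beta_b\mid(a,b)\in\Lambda].$$
This is a toric variety of dimension $2d-1$. Take two copies of it, and denote the coordinates $\alpha_a\beta_b$ on them by $A_{ab}$ and $B_{ab}$. We define
$$X_d=\{A_{11}-B_{11}=xy\}\subset Y\times Y\times\mathbb{A}^2.$$
It is an integral scheme, since $S[x,y]/(xy-s)$ embeds in $S[x^{\pm1}]$ for any domain $S$ and any nonzero $s\in S$.

\begin{lem}\label{lem:chart}
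Some Schubert variety in the flag variety of $GL_{4d-1}$ has an open subset isomorphic to the product of $X_d$ and an affine space.
\end{lem}

{\em Proof.} Let $\Omega$ be the affine space of block matrices
$$Z=\begin{pmatrix}
A'&a'&I&0&0&0&0\\
a''&e&0&x&b''&1&0\\
I&0&0&0&0&0&0\\
0&y&0&1&0&0&0\\
0&b'&0&0&B'&0&I\\
0&1&0&0&0&0&0\\
0&0&0&0&I&0&0
\end{pmatrix},$$
where the rows and the columns are divided into blocks of sizes
$$d-1,\ 1,\ d-1,\ 1,\ d-1,\ 1,\ d-1.$$
The $1$'s form a permutation matrix $v$, and the free entries are exactly those which lie above the $1$ in their column and to the left of the $1$ in their row. Thus $\Omega$ is the opposite Schubert cell at $v$. Here the flag variety is the quotient of $GL_{4d-1}$ by the lower triangular group acting on the left, and the Schubert varieties are the orbit closures of the upper triangular group acting on the right.

By \cite[Lem.~A.4]{KL} (see also \cite{WY}), if a Schubert variety $W$ meets $\Omega$, then an open subset of $W$ is the product of $W\cap\Omega$ and an affine space. In particular $W\cap\Omega$ is reduced and irreducible. Upper bounds on the ranks of northwest submatrices define a union of Schubert varieties. Hence every irreducible component of the locus which such bounds define in $\Omega$ has the form $W\cap\Omega$.

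Let $A=(A_{ab})$ be the $d\times d$ matrix obtained from
$\left(\begin{smallmatrix}A'&a'\\a''&e\end{smallmatrix}\right)$
by reversing the order of the rows and of the columns, and put
$$B=(B_{ab})=\begin{pmatrix}e-xy&b''\\b'&B'\end{pmatrix}.$$
Then $\Omega=\{(A,B,x,y)\mid A_{11}-B_{11}=xy\}$. We write $Z[i,j]$ for the northwest $i\times j$ submatrix of $Z$, and similarly for $A$ and $B$. Row and column operations with the $1$'s as pivots give, for $0\le i,j\le d-1$,
$$\begin{aligned}
\operatorname{rk}Z[d+i,\,d+j]&=i+j+\operatorname{rk}A[d-j,\,d-i],\\
\operatorname{rk}Z[2d+i,\,2d+j]&=2d-1+\operatorname{rk}B[i+1,\,j+1].
\end{aligned}$$
Therefore the conditions
$$\operatorname{rk}A[i,\,d+2-i]\le1,\qquad \operatorname{rk}B[i,\,d+2-i]\le1\qquad(2\le i\le d)$$
are northwest rank conditions on $Z$.

On the open set where $A_{11}B_{11}\ne0$, these conditions say precisely that $A_{ab}=A_{a1}A_{1b}/A_{11}$ and $B_{ab}=B_{a1}B_{1b}/B_{11}$ for all $(a,b)\in\Lambda$. They do not involve the entries outside $\Lambda$. So on this open set their locus agrees with the irreducible variety which is the product of $X_d$ and the affine space of the remaining entries. This product is thus an irreducible component of the locus.
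\qed

\vspace{3mm}

Schubert varieties are strongly $F$-regular \cite{LRT}, so $X_d$ is normal. The same is true of $Y$, because the open set $\{x\ne0\}$ of $X_d$ is $Y\times Y\times\mathbb{G}_m$.

\begin{lem}\label{lem:ladder}
The variety $Y$ has toric prime divisors $G_1,\dots,G_d$ along each of which $\alpha_1\beta_1$ vanishes to order one. Moreover, a Laurent monomial in the coordinates of $Y$ can be chosen with arbitrarily prescribed orders along $G_1,\dots,G_d$.
\end{lem}

{\em Proof.} We write $[\,\cdot\,]$ for $1$ if the enclosed condition holds and for $0$ otherwise. For $1\le i\le d$, the formula
$$\nu_i(\alpha_a\beta_b)=[a\le i]-[b\ge d+2-i]$$
defines an integral linear form on the character lattice of $Y$. It is non-negative on the generators, since $a\ge i+1$ and $b\ge d+2-i$ imply $(a,b)\notin\Lambda$. Also $\nu_i(\alpha_1\beta_1)=1$.

Regard the generators as the edges of a bipartite graph whose $2d$ vertices are the rows and the columns. The subgraph of edges with $\nu_i=0$ has exactly two connected components. One consists of the rows $a\le i$ and the columns $b\ge d+2-i$, and the other consists of the remaining rows and columns. (For $i=1$ or $i=d$, one of them is a single vertex.) Indeed, within each of these two sets, the first row is joined to every column and the first column is joined to every row. So these generators span a space of dimension $2d-2$, and $\nu_i$ is the valuation of a toric divisor $G_i$.

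The last assertion holds because the matrix $\nu_i(\alpha_a\beta_1)=[a\le i]$ is unitriangular.
\qed

\begin{thm}\label{thm:Schubert}
In every characteristic $p>0$, there is a Schubert variety in the flag variety of $GL_{27}$ with an affine open subset $\Spec R$ such that $R$ does not have FFRT and $D(R)$ is not simple. If $p$ is odd, FFRT already fails for an affine open subset of a Schubert variety for $GL_{15}$.
\end{thm}

{\em Proof.} Let $\Spec R$ be the open subset in Lemma \ref{lem:chart}. Let $T_Y$ be the torus of $Y$. In $T_Y\times T_Y\times\mathbb{G}_m^2$, consider the subgroup on which the characters $A_{11}$, $B_{11}$ and $xy$ agree. It is a torus, because $\alpha_1\beta_1$ is a primitive character of $T_Y$. Let $T$ be its product with the diagonal torus of the affine space factor.

Then $T$ acts faithfully on $\Spec R$, and the field of invariant rational functions is $k(t)$ with $t=A_{11}/B_{11}$. Giving degree $2$ to the $A_{ab}$ and $B_{ab}$ and degree $1$ to the other coordinates, we see that $R$ is of complexity one.

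On the open set $\{x\ne0\}$, the divisors $G_i$ of the first copy of $Y$ give $d$ divisors of multiplicity one over $t=0$. Those of the second copy give $d$ such divisors over $t=\infty$. On the open set where both copies of $Y$ are replaced by $T_Y$, the equation of $X_d$ reads
$$(t-1)B_{11}=xy.$$
There $\{x=0\}$ and $\{y=0\}$ are two divisors of multiplicity one over $t=1$.

The coordinates of the two copies of $Y$ are units along the last two divisors. The function $x$ has orders $1$ and $0$ along them, and it is a unit along the first $2d$ divisors. By Lemma \ref{lem:ladder}, a Laurent monomial $h$ therefore gives a balanced system at the points $0,\infty,1$ for any choice of
$$m_1,m_2\le d,\qquad m_3=2,\qquad r_i\ge m_i,\qquad p\nmid r_i.$$
For $d=7$ we have $4d-1=27$, and we make the following choices.
$$\begin{array}{c|c|c|c}
 & (m_1,r_1)=(m_2,r_2) & (m_3,r_3) & \kappa\\ \hline
p\ne2,7 & (7,7) & (2,2) & 3/14\\
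p=2 & (7,7) & (2,3) & 1/21\\
p=7 & (6,6) & (2,2) & 1/6
\end{array}$$
For $d=4$ and odd $p$, the choices $(4,4),(4,4),(2,2)$ give $\kappa=0$. Both assertions now follow from Theorem \ref{thm:main}.
\qed

\end{document}
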